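\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{thmAp}{Theorem $\mathbf{1'}$}
\newtheorem*{thmBp}{Theorem $\mathbf{2'}$}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{quest}[lem]{Question}
\newtheorem{notat}[lem]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Pseudo-Riemannian manifolds with few non-closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a pseudo-Riemannian metric all of whose geodesics are closed is definite. For surfaces this is due to Mounoud and Suhr, who left the general case open. In fact, if the metric is indefinite, then uncountably many non-closed geodesics start in every neighborhood of every lightlike direction, and a non-closed geodesic passes through almost every point. Neither compactness nor completeness is assumed. For complete Riemannian manifolds we show that either the geodesics through a given point are all closed and have a common period, or uncountably many of them are not closed.
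\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The round sphere, and many other Riemannian manifolds, have only closed geodesics \cite{Be}. Can a metric of indefinite signature, a Lorentzian metric for instance, have the same property? If not, how many non-closed geodesics must it have, and where are they to be found? The first question was raised by P.~Mounoud and S.~Suhr in \cite{MS}. They proved that every Lorentzian surface contains a non-closed geodesic (\cite{MS}, Theorem~6.4). We know of no earlier answer in general dimension.

There is no obstruction if one looks at a single causal type. The spacelike geodesics of de Sitter space are closed, and so are the timelike geodesics of anti-de Sitter space and the lightlike geodesics of $S^1\times S^{n-1}$ with its standard Lorentzian metric. Nor is the question settled by the general theory of foliations by circles. Such a foliation need not come from a circle action \cite{Su}. By Wadsley's theorem \cite{Wa} it does, if it is orientable and its leaves are geodesics of a Riemannian metric. Mounoud and Suhr extend this to pseudo-Riemannian geodesic foliations without lightlike leaves, but they also construct examples which show that the restriction on the leaves cannot be dropped.

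Our main result answers the first question in every dimension and signature, and shows that the obstruction is local. To state it, let $(M,g)$ be a connected pseudo-Riemannian manifold of dimension $n\ge2$. Let $D=(TM\setminus0)/\R_{>0}$ be its bundle of directions. It has dimension $2n-1$, and the geodesics define a 1-dimensional foliation $\cF$ of $D$. A geodesic, or its initial direction, is called \emph{closed} if the corresponding leaf is compact. Thus a closed lightlike geodesic is allowed to come back with a positive multiple of its initial velocity. If $g$ is indefinite, the lightlike directions form a saturated hypersurface $C\subset D$, the \emph{light cone}. We write $\cH^k$ for $k$-dimensional Hausdorff measure.

\begin{thmA}
Let $g$ be indefinite. Then in every open subset of $D$ which meets the light cone the non-closed directions form a set of positive $\cH^{2n-2}$-measure. In particular, there are uncountably many non-closed geodesics. Moreover, a non-closed geodesic passes through almost every point of $M$.
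\end{thmA}

The proof uses a form of Wadsley's theorem which needs only the geodesics through one point, and which permits some of them to be non-closed. In the Riemannian case it reads as follows.

\begin{thmB}
Let $x$ be a point of a complete Riemannian manifold $M$ of dimension at least $2$. Then either all geodesics through $x$ are closed and have a common period, or uncountably many of them are not closed.
\end{thmB}

In the first case $M$ is compact, $\pi_1(M)$ is finite and the ring $H^*(M;\mathbb{Q})$ is generated by one element, by the theorem of Bott, Samelson and B\'erard-Bergery (\cite{Be}, Theorem~7.37). Besse asks whether the geodesics from $x$ have a common return time as soon as each of them returns to $x$ (\cite{Be}, Question~7.70). Bauermeister \cite{Ba} proved this for analytic metrics. Theorem~2 proves it for smooth metrics if the geodesics close up smoothly. It says nothing about loops with a corner at $x$.

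The method comes from E.~Vogt's work \cite{Vo} on foliations with few non-compact leaves, which builds on \cite{Ep} and \cite{EMS}. Vogt shows that a foliation of codimension 2 on a compact manifold is a Seifert fibration unless it has uncountably many non-compact leaves. The step which we borrow is his version (\cite{Vo}, Proposition~4.1) of a lemma of Weaver \cite{We}. A continuum in a transversal is divided into pieces according to the period of the leaves. A look at the linear holonomy shows that these pieces are closed, once countably many points have been set aside. The non-compact leaves contribute countably many further closed sets. A theorem of Sierpi\'nski then leaves room for only one piece. In \cite{Vo} the argument with the linear holonomy depends on the codimension being 2. We work with Reeb flows, in any dimension, and use instead that a symplectic map which fixes a Lagrangian subspace pointwise is unipotent. This gives a common period for the spacelike geodesics, and another for the timelike ones.

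In the second half of the proof the light cone plays the part of the bad set of \cite{EMS} and \cite{Vo}. As in those papers, we choose a leaf of the bad set at which the foliation of this set is as regular as possible, and examine leaves which approach it from outside. There the contradiction comes from a closed form which is positive on the bad leaves. We have no such form, and use the Liouville form in its place. It shows that a nearby geodesic of small energy $\eps$ is displaced at each turn by nearly $\eps a$, for a fixed vector $a\ne0$. A common period would force this geodesic to close up within a number of turns of order $|\eps|^{-1/2}$. During this time the displacements can neither cancel nor carry the geodesic away. We obtain the following more precise result.

\begin{thmAp}
Let $g$ be indefinite. There is a set $K\subset C$, contained in a countable union of hypersurfaces of $C$, such that for every $y\in C\setminus K$ one of the following statements holds:
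\begin{itemize}
\item[\rm(i)] the direction $y$ is not closed, or
\item[\rm(ii)] for every neighborhood $U$ of $y$ in $D$ the non-closed spacelike directions in $U$ form a set of positive $\cH^{2n-2}$-measure, those among them which have the same base point as $y$ form a set of positive $\cH^{n-2}$-measure, and the same is true for timelike directions.
\end{itemize}
\end{thmAp}

To deduce Theorem~1, let $U$ be an open set meeting $C$. If some direction in $(U\cap C)\setminus K$ is closed, apply (ii). Otherwise $(U\cap C)\setminus K$ consists of non-closed directions, and it has positive measure in the $(2n-2)$-manifold $C$. Countably many leaves of $\cF$ cannot cover a set of positive $\cH^{2n-2}$-measure, because $2n-2\ge2$. Finally, $C$ is a fibre bundle over $M$, and by Fubini's theorem almost no fibre is contained in $K$. If the fibre over $x$ is not contained in $K$, then (i) or (ii) provides a non-closed geodesic through $x$.

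Theorem~$1'$ also shows that already two of the three causal types are in conflict. If all timelike or all spacelike geodesics are closed, then the closed lightlike directions lie in countably many hypersurfaces of $C$. If all lightlike geodesics are closed, as they are on the Zollfrei manifolds of Guillemin \cite{Gu}, then there are uncountably many non-closed geodesics of each of the other two types.

Next we state the result behind Theorem~2. A subset of a $d$-manifold will be called \emph{thin} if it is a countable union of sets of finite $\cH^{d-1}$-measure. Countable sets and countable unions of hypersurfaces are thin.

\begin{thmBp}
Let $\lambda$ be a contact form on a manifold $Y$, with local Reeb flow $\varphi$. Let $S\subset Y$ be a connected submanifold of dimension $d\ge1$ such that each tangent space $T_uS$ contains a Lagrangian subspace of $(\ker\lambda_u,d\lambda)$. Let $N$ be the set of points of $S$ whose orbits are not closed. Assume that
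\begin{itemize}
\item[\rm(i)] $\cH^{d-1}(N)=0$, or
\item[\rm(ii)] $N$ is thin in $S$ and $\varphi$ is complete.
\end{itemize}
Then there exists $\ell>0$ such that $\varphi_\ell(u)=u$ for almost all $u\in S$. In case {\rm(ii)} this holds for all $u\in S$.
\end{thmBp}

The hypothesis on the tangent spaces holds if $S$ is Legendrian, and also if $S$ is open in $Y$. It is not required that $S$ be compact or invariant. Theorem~2 follows by taking for $Y$ the unit tangent bundle and for $S$ its fibre over $x$, since a geodesic passes through $x$ in only countably many directions.

Section~\ref{sec:examples} contains two examples which mark the limits of Theorems~1 and~$1'$, and two questions which we cannot answer. In Section~\ref{sec:return} we collect some facts about return maps. Theorem~$2'$ is proved in Section~\ref{sec:reeb}, and Theorem~$1'$ in Section~\ref{sec:cone}.

All manifolds are second countable and without boundary. Manifolds, metrics and forms are $C^\infty$. Hausdorff measures are taken with respect to an auxiliary Riemannian metric, whose choice does not affect any statement. Countable sets may be finite or empty.

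\section{Metrics having many closed geodesics}\label{sec:examples}

Let $M=S^1\times S^{n-1}$ carry the metric $-d\theta^2+g_0$, where both factors are unit spheres. A geodesic with speed $a$ in the first factor and speed $b$ in the second is closed if and only if $ab=0$ or $b/a$ is rational. So all lightlike directions are closed, and the closed directions are dense in $D$. The set of non-closed directions found in Theorem~1 therefore need not have interior points. The geodesics with $b/a=(k+1)/k$ are spacelike and approach the light cone as $k\to\infty$. They close up after $k$ turns and have length $2\pi\sqrt{2k+1}$. This growth of the length is what we shall find in general in Section~\ref{sec:cone}.

The second example shows that the exceptional set $K$ of Theorem~$1'$ may have to contain a hypersurface.

\begin{prop}
There is a Lorentzian $3$-manifold whose timelike geodesics are all closed, and whose closed lightlike directions form a non-empty hypersurface of $C$.
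\end{prop}

\begin{proof}
Give $SL_2(\R)$ the bi-invariant Lorentzian metric with $g(A,A)=-\det A$ on the Lie algebra. Its geodesics are the curves $h\exp(tA)$, and $A^2=g(A,A)I$. Let $E$ be the matrix whose only non-zero entry is a $1$ in the upper right corner. Put $\Gamma=\{I+kE:k\in\mathbb{Z}\}$ and $M=\Gamma\backslash SL_2(\R)$.

If $g(A,A)=-1$, then $\exp(2\pi A)=I$. Hence all timelike geodesics are closed. If $A$ is lightlike, then $\exp(tA)=I+tA$. The geodesic $\Gamma h\exp(tA)$ is closed if and only if $I+t\,hAh^{-1}\in\Gamma$ for some $t>0$, that is, if and only if $hAh^{-1}$ is a multiple of $E$. The map which assigns to $(h,A)$ the direction of $hAh^{-1}$ is a submersion onto the two circles of lightlike directions of the Lie algebra. So this condition defines a hypersurface.
\end{proof}

Our results do not decide the following.

\begin{quest}
Is there an indefinite metric for which all geodesics through one particular point are closed? Is there one for which all spacelike and all timelike geodesics are closed?
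\end{quest}

\section{Return maps and their flat points}\label{sec:return}

Nothing in this section is new. Arguments of this kind are familiar from the study of absolutely periodic orbits in spectral theory; see \cite{SV}.

\begin{notat}\label{not:chart}
Let $X$ be a nowhere vanishing vector field on a manifold $Y$, with local flow $\varphi$, and let
\[
Z=\{(u,t)\in Y\times(0,\infty):\ \varphi_t(u)\text{ is defined and equal to }u\}.
\]
Given $(u_0,t_0)\in Z$, choose coordinates $(r,z)$ near $u_0$ in which $X=\partial/\partial r$. By the implicit function theorem there is a neighborhood $U\times I$ of $(u_0,t_0)$ such that for each $u\in U$ the equation $r(\varphi_t(u))=r(u)$ has exactly one solution $t=\tau(u)$ in $I$, and $\tau$ is smooth. Put
\[
G(u)=z\bigl(\varphi_{\tau(u)}(u)\bigr)-z(u).
\]
We call $(U,I,\tau,G)$ a \emph{return chart}. We have
\[
Z\cap(U\times I)=\{(u,\tau(u)):G(u)=0\},
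\]
and countably many return charts suffice to cover $Z$. If $G(u)=0$ and $t=\tau(u)$, then differentiation gives, for $\xi\in T_uY$,
\begin{equation}\label{eq:return}
d\varphi_t(\xi)+d\tau(\xi)X=\xi+\bigl(0,dG(\xi)\bigr).
\end{equation}
\end{notat}

A smooth map to a Euclidean space is \emph{flat} at a point if it vanishes there together with all its derivatives.

\begin{lem}\label{lem:flat}
The zeros of a smooth map $G$ at which $G$ is not flat lie in a countable union of hypersurfaces.
\end{lem}

\begin{proof}
We may work in a chart. At such a zero there is a partial derivative $f$ of a component of $G$, possibly of order $0$, with $f=0$ and $df\neq0$. There are countably many such functions $f$, and each set $\{f=0,\ df\ne0\}$ is a hypersurface.
\end{proof}

\begin{defn}
A closed orbit is \emph{flat} if its first return map on a small transversal has the same Taylor series as the identity at the point where the orbit meets the transversal.
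\end{defn}

Return maps on different transversals are smoothly conjugate. Thus flatness depends only on the orbit, as a leaf of the foliation defined by $X$.

\begin{prop}\label{prop:nonflat}
The closed orbits which are not flat lie in a countable union of hypersurfaces of $Y$.
\end{prop}

\begin{proof}
Fix countably many return charts covering $Z$. Let $u$ lie on a closed orbit of least period $t$, and choose one of these charts with $(u,t)\in U\times I$. On a small neighborhood of $u$ in the transversal $\{r=r(u)\}$ the first return map is $z\mapsto z+G(r(u),z)$. If the orbit is not flat, then $u$ is a zero of $G$ at which $G$ is not flat. Now apply Lemma~\ref{lem:flat}.
\end{proof}

\section{Periods of Reeb orbits and the proof of Theorem $2'$}\label{sec:reeb}

Let $Y,\lambda,S,N$ be as in Theorem~$2'$, and let $X$ be the Reeb field. Recall that $\lambda(X)=1$ and that $\varphi$ preserves $\lambda$. The least period of an orbit is not continuous, even where it is bounded. We replace it by the least period of the orbit together with the tangent space of $S$.

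\begin{defn}
Let $Z^*$ be the set of all $(u,t)\in Z$ such that $u\in S$ and $d\varphi_t(\xi)=\xi$ for every $\xi\in T_uS$. Let $S^*$ be the projection of $Z^*$ to $S$. For $u\in S^*$ let $p(u)$ be the least $t$ with $(u,t)\in Z^*$.
\end{defn}

For $u\in S^*$ the times $t\in\R$ at which $\varphi_t$ fixes $u$ and $T_uS$ form a subgroup of the group of periods of $u$. Hence $(u,t)\in Z^*$ if and only if $t$ is a positive integer multiple of $p(u)$. The set $Z^*$ is locally closed in $S\times(0,\infty)$, and hence $\sigma$-compact. So the sets $\{p\le T\}$ are $\sigma$-compact, and $p$ is a Borel function.

\begin{lem}\label{lem:sard}
The set $S\setminus(S^*\cup N)$ is thin, and $p(S^*)\subset\R$ has Lebesgue measure $0$.
\end{lem}

\begin{proof}
Cover $Z$ by countably many return charts. Let $(u,t)\in Z$, with $u\in S$, lie in one of them.

Assume that $dG$ vanishes on $T_uS$. Applying $\lambda$ to (\ref{eq:return}) we find that $d\tau$ vanishes on $T_uS$, and then (\ref{eq:return}) shows that $(u,t)\in Z^*$. Thus every point of $S\setminus(S^*\cup N)$ is a zero of one of the maps $G|_{S\cap U}$ at which this map is not flat. The first claim follows from Lemma~\ref{lem:flat}.

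Now assume that $(u,t)\in Z^*$. Then the $r$-component of (\ref{eq:return}) shows that $d\tau$ vanishes on $T_uS$. Hence every value of $p$ is a critical value of one of the functions $\tau|_{S\cap U}$. The second claim follows from Sard's theorem.
\end{proof}

The next lemma is the only place where the hypothesis on the tangent spaces of $S$ is used.

\begin{lem}\label{lem:unipotent}
If $(u,t)\in Z^*$, then the automorphism $A=d\varphi_t$ of $T_uY$ is unipotent.
\end{lem}

\begin{proof}
The map $A$ fixes $X$, and it preserves $\ker\lambda_u$ and the symplectic form $d\lambda$ on this space. It is the identity on a Lagrangian subspace $L\subset T_uS$. Since $d\lambda$ identifies $\ker\lambda_u/L$ with the dual of $L$, the map $A$ induces the identity on this quotient too.
\end{proof}

We can now prove the statement which replaces the codimension 2 argument in Weaver's lemma. The telescoping sum in its proof is a known device; compare \cite{SS}.

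\begin{prop}\label{prop:weaver}
Let $u_k\in S^*$ converge to a point $u\in S$ whose orbit is defined for all positive times. Assume that $p(u_k)$ converges to a finite limit $t$. Then $u\in S^*$ and $p(u)=t$.
\end{prop}

\begin{proof}
Since $X(u)\neq0$, points near $u$ do not have arbitrarily small periods. So $t>0$, and $(u,t)\in Z^*$ by continuity. Therefore $t=m\,p(u)$ for an integer $m\ge1$. We have to show that $m=1$.

Put $s_k=p(u_k)/m$ and $f_k=\varphi_{s_k}$. Then $s_k\to p(u)$ and $f_k^m(u_k)=u_k$. Let $A$ be the derivative of $\varphi_{p(u)}$ at $u$. By Lemma~\ref{lem:unipotent} the only eigenvalue of
\[
B=I+A+\dots+A^{m-1}
\]
is $m$, so $B$ is invertible. In a chart of $Y$ around $u$ put $w_k=f_k(u_k)-u_k$. Then $w_k\to0$. For each $j<m$ the maps $f_k^j$ converge to $\varphi_{jp(u)}$ in the $C^1$-topology near $u$. Hence
\[
f_k^{j+1}(u_k)-f_k^j(u_k)=f_k^j(u_k+w_k)-f_k^j(u_k)=A^jw_k+o(|w_k|).
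\]
Summing over $j=0,\dots,m-1$ we obtain $0=Bw_k+o(|w_k|)$. Thus $w_k=0$ for large $k$.

For such $k$ let $A_k$ be the derivative of $f_k$ at its fixed point $u_k$. Since $A_k\to A$, the map $B_k=I+A_k+\dots+A_k^{m-1}$ is invertible for large $k$. For $\xi\in T_{u_k}S$ we have
\[
B_k(A_k\xi-\xi)=A_k^m\xi-\xi=0,
\]
and so $A_k\xi=\xi$. We have shown that $(u_k,s_k)\in Z^*$. By the minimality of $p(u_k)$ this forces $m=1$.
\end{proof}

The next step follows the proof of Proposition~4.1 in \cite{Vo}. It rests on Sierpi\'nski's theorem (\cite{Ku}, \S47 III, Theorem~6): if a compact connected metric space is a countable union of pairwise disjoint closed sets, then it is equal to one of them.

\begin{prop}\label{prop:arc}
Let $J\subset S$ be a compact arc. Assume that the orbits through $J$ are defined for all positive times, and that $J\setminus S^*$ is countable. Then $J\subset S^*$, and $p$ is constant on $J$.
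\end{prop}

\begin{proof}
By Lemma~\ref{lem:sard} there is an unbounded sequence $0=T_0<T_1<T_2<\cdots$ none of whose terms is a value of $p$. Put
\[
F_j=\{u\in J\cap S^*:\ T_j<p(u)<T_{j+1}\}.
\]
Let $u_k\in F_j$ converge to $u\in J$, and let $t$ be a limit point of the sequence $p(u_k)$. By Proposition~\ref{prop:weaver} we have $u\in S^*$ and $p(u)=t$. In particular $t\ne T_j,T_{j+1}$, so $u\in F_j$. This shows that $F_j$ is closed and that $p$ is continuous on $F_j$.

The sets $F_j$, together with the single points of $J\setminus S^*$, form a countable partition of $J$ into closed sets. By Sierpi\'nski's theorem $J=F_j$ for some $j$. Then $p(J)$ is connected and has measure $0$, so it is a point.
\end{proof}

\begin{proof}[Proof of Theorem $2'$]
Let $Q=[0,1]^d$ be a closed cube in a chart of $S$. Consider the segments $J$ which cross $Q$ parallel to a given coordinate axis. They are parametrized by $[0,1]^{d-1}$; for $d=1$ there is just one. A set of $\cH^{d-1}$-measure $0$ is disjoint from almost all of them. A set of finite $\cH^{d-1}$-measure meets almost all of them in finite sets (\cite{Fe}, 2.10.25). Hence a thin set meets almost all of them in countable sets.

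In both cases of the theorem $S\setminus S^*$ is thin, by Lemma~\ref{lem:sard}. So $J\setminus S^*$ is countable for almost every $J$. In case (i) almost every $J$ is disjoint from $N$, so that all orbits through $J$ are closed. In case (ii) all orbits are complete by assumption. Therefore Proposition~\ref{prop:arc} applies to almost every $J$.

Thus the bounded measurable function $\arctan p$, which is defined almost everywhere on $Q$, is constant on almost every segment in each of the $d$ directions. Up to a null set it is unchanged by averaging over any one coordinate, and hence by averaging over all of them. So $p$ is almost everywhere constant on $Q$. Since $S$ is connected, there is a number $\ell>0$ with $p=\ell$ almost everywhere on $S$. In case (ii) the set $\{u\in S:\varphi_\ell(u)=u\}$ is closed and dense in $S$, and so it is all of $S$.
\end{proof}

\section{The light cone and the proof of Theorem $1'$}\label{sec:cone}

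Let $(M,g)$ be indefinite, and let $\pi:TM\to M$ be the projection. Put $H(v)=\frac12g(v,v)$, and define the Liouville form on $TM$ by $\lambda_v(\xi)=g(v,d\pi(\xi))$. Let $X$ be the geodesic vector field and $\varphi$ its local flow. Then
\[
i_Xd\lambda=-dH,\qquad \lambda(X)=2H,\qquad \varphi_t(cv)=c\,\varphi_{ct}(v)\quad(c>0).
\]
The flow preserves $H$, and the Lie derivative of $\lambda$ along $X$ is $dH$. Hence
\begin{equation}\label{eq:pullback}
\varphi_t^*\lambda=\lambda+t\,dH .
\end{equation}

The hypersurfaces $\Sigma_\pm=\{v:g(v,v)=\pm1\}$ are transverse to the radial vector field. So $\pm\lambda$ restricts to a contact form on $\Sigma_\pm$. Its Reeb field is $X$, and the submanifolds $\Sigma_\pm\cap T_xM$ are Legendrian. The projection to $D$ identifies $\Sigma_+$ and $\Sigma_-$ with the open sets of spacelike and timelike directions. Under this identification closed orbits correspond to closed directions.

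The restriction of $\cF$ to $C$ is oriented, so it is defined by a nowhere vanishing vector field. We define $K$ to be the union of its closed leaves which are not flat. Here flatness refers to the return map inside $C$. By Proposition~\ref{prop:nonflat} the set $K$ lies in a countable union of hypersurfaces of $C$.

For the next two lemmas and the proposition after them we fix a closed direction $y\in C\setminus K$. We choose a vector $v\in T_xM$ representing it, and a vector $w\in T_xM$ with $g(v,w)=1$.

\begin{notat}
Let $W\subset M$ be a small hypersurface through $x$ which is transverse to $v$. Let $T$ be a neighborhood of $y$ in the manifold of all directions based at points of $W$. If $T$ is small, it is transverse to $\cF$ and its closure meets the leaf of $y$ only in $y$. The first return map $P$ of $T$ is then defined and smooth near $y$, and it preserves $T_0=T\cap C$.

Let $\wh T$ and $\wh T_0$ be the sets of all vectors whose directions lie in $T$ and $T_0$. The first return map of $\varphi$ on $\wh T$ is defined near the ray through $v$. It covers $P$ and has the form
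\[
\wh P(u)=\varphi_{\tau(u)}(u),
\]
where $\tau$ is smooth and positive. It preserves $H$ and commutes with multiplication by positive scalars.
\end{notat}

We have $d\wh P(\xi)=d\varphi_\tau(\xi)+d\tau(\xi)X$. Therefore (\ref{eq:pullback}) gives
\begin{equation}\label{eq:key}
\wh P^*\lambda=\lambda+\tau\,dH+2H\,d\tau\qquad\text{on }\wh T .
\end{equation}
Note also that $w$, regarded as a vertical vector at $v$, is tangent to $\wh T$ and satisfies $dH(w)=1$. Thus $\wh T_0$ is a regular level set of $H|_{\wh T}$ near $v$.

We use (\ref{eq:key}) twice, first along the light cone and then across it.

\begin{lem}\label{lem:lift}
The map $\wh P$ fixes $v$, and $\wh P|_{\wh T_0}$ has the same Taylor series at $v$ as the identity.
\end{lem}

\begin{proof}
Choose a smooth section $\sigma:T_0\to\wh T_0$ with $\sigma(y)=v$, and put $\alpha=\sigma^*\lambda$. In the coordinates $(z,\rho)\mapsto\rho\,\sigma(z)$ on $\wh T_0$ we have $\lambda=\rho\,\alpha$ and
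\[
\wh P(z,\rho)=\bigl(P(z),b(z)\rho\bigr)
\]
for a smooth positive function $b$.

The form $\alpha$ does not vanish at $y$. Indeed, $d\pi$ maps the tangent space of $\wh T_0$ at $v$ onto $T_xW$, because $dH(w)\neq0$. And $g(v,\cdot)$ does not vanish on $T_xW$, because its kernel is a hyperplane which contains $v$, whereas $v\notin T_xW$.

On $\wh T_0$ equation (\ref{eq:key}) reads $\wh P^*\lambda=\lambda$, that is, $b\,P^*\alpha=\alpha$. Since $y\notin K$, the map $P|_{T_0}$ has the Taylor series of the identity at $y$. So $P^*\alpha-\alpha$ is flat at $y$. As $\alpha_y\neq0$, it follows that $b-1$ is flat at $y$.
\end{proof}

Choose coordinates $(\zeta,\eps)\in\R^{2n-2}\times\R$ on $\wh T$, centered at $v$, with $\eps=H$. Then
\[
\wh P(\zeta,\eps)=\bigl(\zeta+R(\zeta,\eps),\ \eps\bigr)
\]
for a smooth map $R$.

\begin{lem}\label{lem:drift}
There are a vector $a\neq0$ and a constant $c_0$ such that near the origin
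\[
|R(\zeta,\eps)-\eps a|\le c_0\bigl(|\zeta|^3+|\eps|\,|\zeta|+\eps^2\bigr).
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:lift} we have $R(\zeta,0)=O(|\zeta|^3)$. So the estimate holds with $a=\partial_\eps R(0,0)$, by Taylor's formula. At $v$ we have $d\wh P(\partial_\eps)=\partial_\eps+(a,0)$. Evaluating (\ref{eq:key}) on $\partial_\eps$ at $v$, where $H=0$, we obtain
\[
\lambda\bigl((a,0)\bigr)=\tau(v)>0 .
\]
Hence $a\ne0$.
\end{proof}

Put $v_s=v+sw$. For small $s\ne0$ the number $g(v_s,v_s)=2s+s^2g(w,w)$ has the sign of $s$. Let
\[
u_s=\frac{v_s}{|g(v_s,v_s)|^{1/2}}\ \in\ \Sigma_\pm\cap T_xM .
\]
The direction of $u_s$ converges to $y$ as $s\to0$.

\begin{prop}\label{prop:noperiod}
Let $\ell>0$. Then for all sufficiently small $s\neq0$ the vector $\varphi_\ell(u_s)$ is defined and different from $u_s$.
\end{prop}

\begin{proof}
For small $s$ the vector $v_s$ lies in $\wh T$. Let $(\zeta_0,\eps)$ be its coordinates, and put $\delta=|\eps|^{1/2}$. Since $\eps=s+O(s^2)$, we have $\zeta_0=O(\delta^2)$. Put
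\[
t^*=\frac{\ell}{\sqrt2\,\delta}.
\]
By homogeneity it suffices to show that $\varphi_{t^*}(v_s)$ is defined and different from $v_s$.

Let $m$ be the least integer greater than $2t^*/\tau(v)$. There is a constant $c_1$, independent of $s$, such that $m\le c_1/\delta$ for all small $s$. Put $c_2=2c_1|a|$. If $|\zeta|\le c_2\delta$, then the right hand side in Lemma~\ref{lem:drift} is $O(\delta^3)$. So for small $s$ the map $\wh P$ is defined at all such points $(\zeta,\eps)$, and
\begin{equation}\label{eq:step}
|R(\zeta,\eps)-\eps a|\le\tfrac12|a|\,\delta^2\qquad\text{if }|\zeta|\le c_2\delta .
\end{equation}

We claim that for $0\le k\le m$ the point $\wh P^k(v_s)=(\zeta_k,\eps)$ is defined and satisfies
\begin{equation}\label{eq:orbit}
|\zeta_k-\zeta_0-k\eps a|\le\tfrac12\,k\,|a|\,\delta^2
\qquad\text{and}\qquad|\zeta_k|\le c_2\delta .
\end{equation}
For small $s$ the first inequality implies the second, since it gives
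\[
|\zeta_k|\le|\zeta_0|+\tfrac32\,m\,|a|\,\delta^2\le O(\delta^2)+\tfrac32\,c_1|a|\,\delta .
\]
The first inequality is trivial for $k=0$. If both hold for some $k<m$, then the first holds for $k+1$ by (\ref{eq:step}). This proves the claim. In particular,
\[
|\zeta_k-\zeta_0|\ge\tfrac12\,k\,|a|\,\delta^2>0\qquad\text{for }1\le k\le m .
\]

By (\ref{eq:orbit}) the points $\wh P^k(v_s)$, $0\le k\le m$, converge uniformly to $v$ as $s\to0$. So for small $s$ each of the first $m$ returns takes time at least $\tau(v)/2$, and together they take more time than $t^*$. Hence $\varphi_{t^*}(v_s)$ is defined. If it were equal to $v_s$, it would lie in $\wh T$. It would then be one of the points $\wh P^k(v_s)$ with $1\le k\le m$. But we have just seen that none of these is equal to $v_s$.
\end{proof}

\begin{proof}[Proof of Theorem $1'$]
Let $y\in C\setminus K$ be closed, with base point $x$, and let $U$ be a neighborhood of $y$ in $D$. We prove (ii) for spacelike directions. For timelike directions replace $\Sigma_+$ by $\Sigma_-$ and $s>0$ by $s<0$.

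The hypersurface $C$ is transverse to the fibre $D_x$ of $D$ over $x$. So we may shrink $U$ to an open set whose spacelike part $U_+$ is connected and has connected intersection with $D_x$. Let $S\subset\Sigma_+$ be the set of unit vectors with direction in $U_+$, or else the set of those with direction in $U_+\cap D_x$. In the first case $S$ is open and has dimension $d=2n-1$. In the second case it is Legendrian and has dimension $d=n-1$. In both cases $S$ is connected and contains $u_s$ for all small $s>0$. We have to show that the set $N$ of points of $S$ with non-closed orbits has positive $\cH^{d-1}$-measure.

Assume that $\cH^{d-1}(N)=0$. By Theorem~$2'$ there is an $\ell>0$ such that $\varphi_\ell(u)=u$ for almost all $u\in S$. But the set of those $u\in S$ for which $\varphi_\ell(u)$ is defined and different from $u$ is open in $S$, and by Proposition~\ref{prop:noperiod} it is not empty. This is a contradiction.
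\end{proof}

\end{document}
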